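\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qtn}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\wt}{\widetilde}
\newcommand{\ssm}{\smallsetminus}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sing}{Sing}

\title{Rigid surfaces with every rational Chern slope in $(1,3]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
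We show that each rational number in $(1,3]$ is the Chern slope of infinitely many infinitesimally rigid surfaces with ample canonical divisor, irregularity two, and maximal Albanese dimension. No other slope occurs for a rigid surface of general type with maximal Albanese dimension.
\end{abstract}

\section{Introduction}\label{sec:Intro}

Sommese proved that every rational number in $[\frac15,3]$ is the Chern slope $c_1^2/c_2$ of a minimal surface of general type \cite{Sommese}, and Roulleau and Urz\'ua proved that the slopes of simply connected ones are dense in $[2,3]$ \cite{RoulleauUrzua}. Much less is known when the surface is required to be rigid. Its slope then lies in $[\frac57,3]$ by \cite[Thm.\ 2.3]{BauerCatanese}, and the main examples are distributed as follows (see \cite{BauerCatanese, StoverUrzua} for fuller lists):

\begin{enumerate}
\item \textit{Locally symmetric surfaces}: Ball quotients have slope $3$. Irreducible bi-disk quotients and Beauville surfaces have slope $2$.

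\item \textit{Mostow--Siu surfaces and Hirzebruch--Kummer coverings}: The rigid ones listed in \cite{StoverUrzua} form sequences whose slopes have limit points in $[\frac52,\frac83]$.

\item \textit{Bauer--Pignatelli surfaces} \cite{BauerPignatelli}: These are rigid without being infinitesimally rigid, and their slopes tend to $2$ from below.

\item \textit{Stover--Urz\'ua surfaces} \cite{StoverUrzua}: For odd $n\ge3$ there is a rigid surface of slope $3-\frac4{n^2}$ with irregularity two and ample canonical divisor. It is a cyclic cover of a blown-up abelian surface. The case $n=3$ is due to Zuo \cite{Zuo}.
\end{enumerate}

As far as we know, the slopes of rigid surfaces have not been shown to be dense in any interval. We prove that the properties of the surfaces in (4) are compatible with every rational slope in $(1,3]$.

\begin{thm}\label{thm:Main}
Let $r$ be a rational number with $1<r\le3$. There are infinitely many pairwise nonisomorphic smooth complex projective surfaces $X$ such that:
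\begin{enumerate}
\item $X$ has irregularity two and maximal Albanese dimension;
\item $\frac{c_1^2(X)}{c_2(X)}=r$;
\item $K_X$ is ample, so $X$ is minimal of general type;
\item $H^1(X,T_X)=0$, so $X$ is rigid.
\end{enumerate}
\end{thm}

The interval cannot be enlarged. This follows from the principle that obstructions annihilate ambient cohomology, due to Ran, Clemens and Manetti \cite{Ran, Clemens, Manetti}, which has been used before to bound the moduli of irregular surfaces from below (e.g., in \cite{CataneseSchreyer}). We record the form we need.

\begin{prop}\label{prop:Bound}
Let $X$ be a rigid minimal surface of general type whose Albanese image has dimension $d$. Then $2K_X^2\ge10\chi(\calO_X)+d\,p_g(X)$. Consequently the slope of $X$ is at least $\frac{11}{13}$ if $d=1$, and is greater than $1$ if $d=2$.
\end{prop}

Together with the Bogomolov--Miyaoka--Yau inequality, these results give:

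\begin{cor}\label{cor:Main}
The set of Chern slopes of rigid minimal surfaces of general type with maximal Albanese dimension is exactly $\bbQ\cap(1,3]$.
\end{cor}

All our surfaces are abelian covers of blown-up abelian surfaces. In \S\ref{sec:Covers} we reduce their rigidity to a matching problem for sections of line bundles on the branch curves. As in \cite{StoverUrzua, Zuo}, this uses the triviality of the tangent bundle of an abelian surface. It needs neither uniformization nor computer calculations.

In \S\ref{sec:Hirz} we obtain the slopes in $[2,3]$ from Hirzebruch's arrangement of elliptic curves \cite{Hirzebruch}, by changing the local monodromy along a prescribed proportion of the curves. This is a rigid substitute for Sommese's base change.

Slopes near $1$ require a different branch curve. In \S\ref{sec:Pencil} we study a pencil of nodal curves of genus three, which together with two elliptic curves gives a branch locus of slope exactly $1$. It has the numerical invariants of those studied by Penegini and Polizzi \cite{PeneginiPolizzi}, and it is not rigid. In \S\ref{sec:Low} we remove its deformations by adding elliptic curves through torsion points, and then add further curves until the slope is exactly $r$. Controlling deformations of a cover by incidences in its branch locus is a familiar idea; see \cite{Vakil} and \cite{BauerCatanese}. Transversality of the added curves is proved $5$-adically. Proposition \ref{prop:Bound} is proved in \S\ref{sec:Bound}.

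\medskip

We do not determine the slopes of all rigid surfaces. By Proposition \ref{prop:Bound}, the remaining range is out of reach for generically finite covers of abelian surfaces.

\begin{qtn}
Are the slopes of rigid surfaces of general type dense in $[\frac57,1]$? Are the slopes of irregular ones dense in $[\frac{11}{13},1]$?
\end{qtn}

\section{Abelian branched covers}\label{sec:Covers}

Let $A$ be an abelian surface, $n$ a prime, and $G$ a finite vector space over $\bbZ/n$. Let $B=\sum B_i$ be a reduced ample curve on $A$ with at least two irreducible components $B_i$. We assume that its singularities are ordinary, that is, formed by smooth branches with distinct tangents. Let $\Sigma$ be the set of points of multiplicity at least three, and assume that each $B_i$ is smooth away from $\Sigma$. Write $\sigma\colon Y\to A$ for the blowup of $\Sigma$, $E_p$ for the exceptional curve over $p$, and $D_i$ for the strict transform of $B_i$.

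Give each $B_i$, and with it $D_i$, a nonzero \emph{label} $g_i\in G$, so that the labels generate $G$. The label of $E_p$ is $g_p:=\sum_i m_{ip}g_i$, where $m_{ip}$ is the multiplicity of $B_i$ at $p$. Set
\[
D:=\sum_iD_i+\sum_{g_p\ne0}E_p .
\]
For a character $\chi\in\Hom(G,\bbZ/n)$, the \emph{weights} $a_i,a_p\in\{0,\frac1n,\dots,\frac{n-1}n\}$ are defined by $na_i\equiv\chi(g_i)$ and $na_p\equiv\chi(g_p)$ modulo $n$. We put
\[
k_p:=\Big\lfloor\sum_i m_{ip}a_i\Big\rfloor=\sum_i m_{ip}a_i-a_p .
\]
We call the labelled curve \emph{admissible} if:
\begin{enumerate}
\item[(a)] any two components of $D$ that meet have linearly independent labels;
\item[(b)] for every $\chi$, the divisor $\sum na_iB_i$ is divisible by $n$ in $\Pic(A)$;
\item[(c)] $g_p=0$ at every point of multiplicity exactly three.
\end{enumerate}
Since $\Pic^0(A)$ is divisible, (b) depends only on classes in the N\'eron--Severi group.

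Choose an $n$-th root $\calM_\chi$ of $\calO_A(\sum na_iB_i)$ for each $\chi$ in a basis of the character group. Normalizing $Y$ in the compositum of the corresponding cyclic covers gives a $G$-cover $\pi\colon X\to Y$ branched over $D$. By Pardini's theory \cite[\S\S2--4]{Pardini}, $X$ is smooth because of (a), and
\begin{equation}\label{eq:Pardini}
\pi_*\calO_X\cong\bigoplus_\chi\calL_\chi^{-1},\qquad
\pi_*T_X\cong\bigoplus_\chi T_Y(-\log D^\chi)\otimes\calL_\chi^{-1}.
\end{equation}
Here $D^\chi$ is the union of the components of $D$ whose weight is not $\frac{n-1}n$. For every $\chi$ we have $\calL_\chi=\sigma^*\calM_\chi(-\sum k_pE_p)$ for a line bundle $\calM_\chi\equiv\sum a_iB_i$, which is the chosen root when $\chi$ is in the basis. Thus
\[
\calL_\chi\equiv\sum a_iD_i+\sum a_pE_p,\qquad \calL_\chi\cdot E_p=k_p .
\]
For $\chi\neq0$ this class is effective and nonzero, so $H^0(Y,\calL_\chi^{-1})=0$. Hence $X$ is connected. It has maximal Albanese dimension because it maps onto $A$.

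With $\kappa:=1-\frac1n$ and $e$ the topological Euler characteristic, the Chern numbers are
\begin{equation}\label{eq:Chern}
\frac{c_1^2(X)}{|G|}=(K_Y+\kappa D)^2,\qquad
\frac{c_2(X)}{|G|}=e(Y)-\kappa\sum_{R\subset D}e(R)+\kappa^2\,|\Sing D|,
\end{equation}
where $R$ runs over the components of $D$.

\begin{lem}\label{lem:Ample}
The divisor $K_X$ is ample.
\end{lem}

\begin{proof}
It is the pullback of $K:=K_Y+\kappa D=\sum c_pE_p+\kappa\sum D_i$, where $c_p=1$ if $g_p=0$ and $c_p=1+\kappa$ otherwise. Since $\kappa\ge\frac12$, condition (c) gives $K\cdot E_p=\kappa\sum_im_{ip}-c_p>0$. By adjunction,
\[
K\cdot D_i=\kappa\,(2g(D_i)-2)+(1-\kappa)K_Y\cdot D_i+\kappa(D-D_i)\cdot D_i .
\]
This is positive, because $g(D_i)\ge1$ and $B_i$ meets another component of $B$. Every other curve meets the support of $K$, as $B$ is ample. So $K$ is effective and positive on all curves, and the Nakai--Moishezon criterion applies.
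\end{proof}

The next lemma will control the irregularity.

\begin{lem}\label{lem:KV}
Let $\chi\ne0$. Suppose that $B_i$ and $B_j$ have nonzero weight, that $B_i$ is an elliptic curve with $B_i\cdot B_j>0$, and that each $p\in\Sigma\cap B_i$ has $a_p\ne0$ or $k_p=1$. Then $H^1(Y,\calL_\chi^{-1})=0$.
\end{lem}

\begin{proof}
For $c\gg0$ the effective divisor $J:=c\,\sigma^*B_i+D_j$ is nonnegative on its components and has $J^2>0$, so it is nef and big. Let $E'$ be the sum of the $E_p$ with $p\in B_i$ and $a_p=0$. For small rational $\epsilon>0$, the class $\calL_\chi+E'-\epsilon J$ is represented by a $\bbQ$-divisor with simple normal crossing support and coefficients in $[0,1)$. The Kawamata--Viehweg theorem \cite[\S5]{EsnaultViehweg} gives $H^1(K_Y+\calL_\chi+E')=0$. This line bundle has degree $k_p-2=-1$ on each component of $E'$, so it has no sections on $E'$. Therefore $H^1(K_Y+\calL_\chi)=0$, and we conclude by Serre duality.
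\end{proof}

We now turn to rigidity. Let $N_i:=\sigma^*T_A|_{D_i}/T_{D_i}\cong\omega_{D_i}$ be the normal bundle of the immersion $D_i\to A$. View $\calO_{E_p}(1)$ as the quotient of $T_pA\otimes\calO_{E_p}$ by the tautological line bundle. At a point of $D_i\cap E_p$, both bundles have as fiber the quotient of $T_pA$ by the tangent line to the corresponding branch of $B_i$.

Define $W_\chi$ to be the space of collections
\begin{align*}
v_p&\in H^0(E_p,\calO_{E_p}(1)\otimes\calL_\chi^{-1})&&(p\in\Sigma),\\
s_i&\in H^0(D_i,N_i\otimes\calL_\chi^{-1})&&(a_i\ne\tfrac{n-1}n)
\end{align*}
such that $v_p$ and $s_i$ agree at every point of $D_i\cap E_p$. Each translation invariant vector field on $A$ gives an element of $W_0$. We will constantly use two facts:
\begin{itemize}
\item $v_p$ is a section of a line bundle of degree $1-k_p$;
\item if $B_i$ is elliptic and $\calL_\chi\cdot D_i>0$, then $s_i=0$, because $N_i$ is trivial.
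\end{itemize}

\begin{prop}\label{prop:Criterion}
Suppose that:
\begin{enumerate}
\item $B$ contains four elliptic curves whose directions have nonreal cross ratio;
\item $W_0$ consists only of the translation invariant vector fields;
\item $H^1(Y,\calL_\chi^{-1})=0$ and $W_\chi=0$ for all $\chi\ne0$.
\end{enumerate}
Then $q(X)=2$ and $H^1(X,T_X)=0$.
\end{prop}

\begin{proof}
The irregularity is read off from \eqref{eq:Pardini}. Fix $\chi$, and let $D'$ be the sum of the $D_i$ contained in $D^\chi$. The quotient of $T_Y(-\log D')$ by $T_Y(-\log D^\chi)$ is a sum of sheaves $\calO_{E_p}(E_p)$. After twisting by $\calL_\chi^{-1}$ these have degree $-1-k_p<0$. It therefore suffices to prove that $H^1(T_Y(-\log D')\otimes\calL_\chi^{-1})=0$.

The kernel of $\sigma^*T_A\to\bigoplus\calO_{E_p}(1)$ is $T_Y$. Hence the kernel of
\[
\sigma^*T_A\longrightarrow\bigoplus_p\calO_{E_p}(1)\oplus\bigoplus_{D_i\subset D'}N_i
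\]
is $T_Y(-\log D')$. Call the image $\calQ$. Local sections of $\calQ$ satisfy the matching conditions, so $H^0(\calQ\otimes\calL_\chi^{-1})\subset W_\chi$. Since $\sigma^*T_A\cong\calO_Y^2$, the long exact sequence and (3) finish the proof for $\chi\neq0$.

For $\chi=0$, the same sequence and (2) embed $H^1(T_Y(-\log D'))$ in the kernel of $H^1(A,T_A)\to\bigoplus H^1(D_i,N_i)$. Identify $H^1(A,T_A)$ with the space of antilinear endomorphisms of $T_0A$. If $B_i$ is elliptic, an endomorphism dies in $H^1(D_i,N_i)$ exactly when it preserves the direction of $B_i$. Take coordinates in which the directions in (1) are spanned by $(1,0),(0,1),(1,1),(1,c)$ with $c$ nonreal. An antilinear map preserving the first three is a multiple of complex conjugation, and it preserves the fourth only if it is zero.
\end{proof}

\section{Covers over Hirzebruch's arrangement}\label{sec:Hirz}

From now on $\zeta=e^{\pi i/3}$, $R=\bbZ[\zeta]$ and $T=\bbC/R$. In this section $A=T\times T$, with coordinates $(z,w)$. The four curves $w=\delta z$ for $\delta\in\{0,1,\zeta\}$ and $z=0$ for $\delta=\infty$ meet pairwise only at the origin, and transversally.

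Let $B^\delta$ be the preimage of the curve of direction $\delta$ under multiplication by $N$, where $N$ is a multiple of $n$. It is a disjoint union of $N^2$ elliptic curves, which we call \emph{lines}, and its class is divisible by $n$. Put $B=\sum B^\delta$. Then $\Sigma=A[N]$ consists of $t:=N^4$ quadruple points, and $B$ has no other singularities. Each line contains $N^2$ points of $\Sigma$, and $B^\delta\cdot B^{\delta'}=t$ for $\delta\ne\delta'$. Condition (1) of Proposition \ref{prop:Criterion} holds since $\zeta$ is not real.

\begin{lem}\label{lem:HirzInv}
The space $W_0$ consists of translation invariant vector fields.
\end{lem}

\begin{proof}
For $\chi=0$ the $s_i$ are constants and $v_p\in T_pA=\bbC^2$. Matching along $B^\infty$ and $B^0$ gives $v_{(z,w)}=(f(z),f'(w))$ for functions $f,f'$ on $T[N]$. Matching along $B^1$ shows that $f'(w)-f(z)$ depends only on $w-z$. Thus $f(z+u)-f(z)=f'(w+u)-f'(w)$ for all $z,w,u\in T[N]$. Summing over $z$ shows that $f'$ is constant, and then so is $f$.
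\end{proof}

For a line $B_i$ we have
\begin{equation}\label{eq:LineDeg}
\calL_\chi\cdot D_i=\sum_{p\in\Sigma\cap B_i}(a_p-a_i)>-N^2 .
\end{equation}
So $s_i=0$ if it vanishes at all $N^2$ points of $D_i$ over $\Sigma$. \emph{To prove that $W_\chi=0$, it therefore suffices to show that every $v_p$ is zero.}

Call $\chi$ \emph{balanced} if, for some $0<a<1$, all lines in two of the directions have weight $a$ and all lines in the other two have weight $1-a$.

\begin{lem}\label{lem:Balanced}
Let $\chi$ be balanced. Then $W_\chi=0$. If $a\ne\frac12$, then $H^1(Y,\calL_\chi^{-1})=0$. If $a=\frac12$, the same holds after twisting $\calM_\chi$ by a suitable $2$-torsion line bundle.
\end{lem}

\begin{proof}
Every $k_p$ equals $2$, so every $v_p$ is zero. Moreover $H^1(Y,\calL_\chi^{-1})$ is dual to $H^1(A,\calM_\chi\otimes I_\Sigma)$. Choose a direction $\delta$ of weight $b\ge\frac12$ and consider
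\[
0\to\calM_\chi(-B^\delta)\to\calM_\chi\otimes I_\Sigma\to\calM_\chi|_{B^\delta}(-\Sigma)\to0 .
\]
The last sheaf has degree $(1-b)N^2>0$ on each line, so it has no $H^1$. The first, which we call $\calM'$, satisfies
\[
\calM'\cdot B^\delta=(2-b)t>0,\qquad \calM'\cdot\calM'=2(1-b)(2b-1)t .
\]
If $b>\frac12$, then $\calM'$ is ample and we are done. If $b=\frac12$, then $\calM'$ has degree zero on some elliptic curve $T''\subset A$. Since $\Pic^0(A)[2]$ maps onto $\Pic^0(T'')[2]$, after a twist we may assume that $\calM'|_{T''}$ is nontrivial. Then $\calM'$ has no cohomology on the fibers of $A\to A/T''$, and hence none on $A$.
\end{proof}

\begin{rem}
The proof does not use that $n$ is prime. For odd $n$, all nontrivial characters of the cyclic covers in \cite{StoverUrzua} are balanced with $a\neq\frac12$. So the lemma also computes the irregularity of those surfaces by hand.
\end{rem}

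Now let $n\in\{2,3\}$, and let $G$ have basis $g,h$. Fix a rational number $0<\theta<1$, and take $N$ so that $\theta N^2$ is a multiple of $n$. Choose $\theta N^2$ lines of $B^\infty$. We call them, and the points of $\Sigma$ on them, \emph{twisted}. Assign labels as follows:
\[
\begin{array}{c|c|c|c|c}
B^0&B^1&B^\zeta&B^\infty\text{, untwisted}&B^\infty\text{, twisted}\\\hline
g&-g&h&-h&g
\end{array}
\]
Then $g_p=g+h$ at twisted points and $g_p=0$ at the others, and the labelling is admissible. When $n=2$, we put the character with $\chi(g)=\chi(h)=1$ in the basis and choose its root as in Lemma \ref{lem:Balanced}. Let $X_{n,\theta}$ be the resulting surface.

\begin{prop}\label{prop:Twisted}
The surface $X_{n,\theta}$ has irregularity two and is infinitesimally rigid. Its slope is $2+\frac34\theta$ if $n=2$, and $\frac{23+16\theta}{9+4\theta}$ if $n=3$.
\end{prop}

\begin{proof}
We check condition (3) of Proposition \ref{prop:Criterion}. Characters with $\chi(g+h)=0$ are balanced, so assume $\chi(g+h)\ne0$. Then $a_p\ne0$ at twisted points. Every line outside $B^\infty$ contains a twisted point. By \eqref{eq:LineDeg}, such a line has $s_i=0$ whenever its weight is zero.

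Suppose first that $\chi(g)=0$. Then $k_p=1$ at untwisted points, so Lemma \ref{lem:KV} applies with $B_i$ a line of $B^\zeta$ and $B_j$ an untwisted line of $B^\infty$. The lines of $B^0$ and $B^1$ have weight zero. Hence each $v_p$ has two zeros, and so vanishes.

Suppose now that $\chi(g)\ne0$. Lemma \ref{lem:KV} applies with $B_i$ a twisted line and $B_j$ a line of $B^0$. Also $k_p\ge1$ for all $p$, so one zero forces $v_p=0$. If $\chi(h)=0$, the lines of $B^\zeta$ provide this zero. Otherwise $n=3$ and $\chi(g)=\chi(h)$. In that case $k_p=2$, except at twisted points when $\chi(g)=1$. In this last situation a twisted line has $a_i=\frac13$ and its points have $a_p=\frac23$. So $s_i=0$ by \eqref{eq:LineDeg}, which again provides a zero.

By \eqref{eq:Chern}, each point of $\Sigma$ contributes $-c_p^2+8\kappa c_p-4\kappa^2$ to $c_1^2/|G|$, with $c_p$ as in Lemma \ref{lem:Ample}. It contributes $1$ to $c_2/|G|$ if it is untwisted, and $1-2\kappa+4\kappa^2$ if it is twisted. The resulting pairs are:
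\[
\begin{array}{c|c|c}
&\text{untwisted}&\text{twisted}\\\hline
n=2&(2,1)&(11/4,\,1)\\
n=3&(23/9,\,1)&(39/9,\,13/9)
\end{array}
\]
A proportion $\theta$ of the points is twisted, which gives the slopes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main} for $2\le r\le3$]
Proposition \ref{prop:Twisted} covers the rational numbers in $(2,\frac{11}4)\cup(\frac{23}9,3)=(2,3)$.

For $r=2$, take $G=\bbZ/2$, as in \cite{PRR}. The only nontrivial character is balanced, so Proposition \ref{prop:Criterion} applies for a suitable root. The table gives slope $2$.

For $r=3$, take $n=3$ and label $B^0,B^1,B^\zeta,B^\infty$ by $g,-g,h,g+h$ (compare \cite{Hirzebruch, BHH}). Every $g_p$ equals $g-h$, the labelling is admissible, and the table gives slope $3$. Since $K_X$ is ample, $X$ is a ball quotient \cite{Yau}, so $H^1(X,T_X)=0$ by \cite{CalabiVesentini}. A nontrivial character with $\chi(g-h)=0$ is balanced. Any other has all $a_p\neq0$ and has nonzero weight in at least two directions. Lemmas \ref{lem:KV} and \ref{lem:Balanced} therefore give $q(X)=2$.

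In every case $K_X$ is ample by Lemma \ref{lem:Ample}, and $c_2(X)\to\infty$ with $N$.
\end{proof}

\section{A pencil of curves of genus three}\label{sec:Pencil}

Rescale the coordinate on the universal cover of $T$ so that $(x,y)=(\wp,\wp'/2)$ identifies $T$ with the cubic $y^2=x^3+1$. Fix an extension $|\cdot|_5$ of the $5$-adic absolute value to $\bbC$. The cubic has good reduction, and the kernel of reduction is the $R$-submodule
\[
T^1:=\{0\}\cup\{z\in T:\ |x(z)|_5>1\}.
\]
Its torsion is $5$-primary. It contains a point of order $5$, since the reduced curve has fewer than $25$ points killed by $5$.

Let $A_0=T\times T$ have coordinates $(z_1,z_2)$. Put $z_3=z_1+z_2$, $x_i=x(z_i)$, $y_i=y(z_i)$, $Z_i=\{z_i=0\}$, and $Z=Z_1+Z_2+Z_3$. Note that $Z_i\cdot Z_j=1$ for $i\ne j$. If $\mathfrak z$ is the Weierstrass zeta function, the addition formulas say that
\[
\mu:=\mathfrak z(z_3)-\mathfrak z(z_1)-\mathfrak z(z_2)=\frac{y_1-y_2}{x_1-x_2}
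\]
is a rational function with polar divisor $Z$, and that
\begin{equation}\label{eq:Mu}
x_1+x_2+x_3=\mu^2,\qquad d\mu=(x_1-x_3)\,dz_1+(x_2-x_3)\,dz_2 .
\end{equation}
Let $C_\lambda\sim Z$ be the divisor $\mu=\lambda$. Throughout we assume that $|\lambda|_5>1$.

\begin{lem}\label{lem:Curve}
The curve $C_\lambda$ has the following properties.
\begin{enumerate}
\item It has a node at the origin, whose branches are transverse to each $Z_i$. Elsewhere it is smooth and disjoint from $Z$.
\item Its preimage under any isogeny is irreducible.
\item At each of its points, at least one of $z_1,z_2,z_3$ lies in $T^1$.
\item Suppose that $a,b,a+b\in R$ are prime to $5$. If $(a,b)$ is tangent to $C_\lambda$ at a smooth point, then that point lies in $T^1\times T^1$.
\end{enumerate}
\end{lem}

\begin{proof}
At the origin the equation $z_1z_2z_3(\lambda-\mu)=0$ has leading term $z_1^2+z_1z_2+z_2^2$. This gives the node and accounts for all of $C_\lambda\cdot Z_i=2$.

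Away from the origin, \eqref{eq:Mu} shows that $\max|x_i|_5>1$, which proves (3). In the situation of (4) we have $ax_1+bx_2=(a+b)x_3$, so this maximum is attained at least twice. Then two of the $z_i$ lie in $T^1$, and hence all three do. At a singular point other than the origin we would have $x_1=x_2=x_3$. This forces $z_1=z_2$ to be a point of order $3$, which lies in $T^1$ by (3), a contradiction.

Finally, the strict transform $\wt C_\lambda$ on the blowup of the origin has self-intersection $2$. It moves in a pencil without fixed components, so it is nef and big. Its preimage under an isogeny is thus connected as well as smooth.
\end{proof}

The curve $\wt C_\lambda$ has genus three. If $p_1,p_2$ are its points over the node, its normal bundle in the blowup is $\calN_\lambda=\omega_{\wt C_\lambda}(-p_1-p_2)$.

\begin{lem}\label{lem:Jump}
Let $\eta\in\Pic^0(A_0)$. If $\eta$ is nontrivial on each $Z_i$, then $h^0(\calN_\lambda\otimes\eta)=0$. If $\eta$ is trivial on $Z_3$, then $h^0(\calN_\lambda\otimes\eta)\le1$.
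\end{lem}

\begin{proof}
Suppose that $\eta$ is nontrivial. Then it has no cohomology, so $H^0(\calN_\lambda\otimes\eta)$ is the space of sections of $\calO(Z)\otimes\eta$ vanishing to order two at the origin. The restriction of $\calO(Z)$ to $Z_i$ is the bundle of twice the origin. Such a section therefore vanishes on $Z_i$ whenever $\eta|_{Z_i}$ is nontrivial. If this happens for all $i$, we are left with a section of $\eta$, which is zero. If $\eta|_{Z_3}$ is trivial, then $\eta$ is pulled back by $z_3$ and is nontrivial on $Z_1$ and $Z_2$. We are left with $H^0(\calO(Z_3)\otimes\eta)$, which has dimension one.

For trivial $\eta$, Riemann--Roch gives $h^0(\calN_\lambda)=h^0(p_1+p_2)$. The divisor $p_1+p_2$ is the fiber over $0$ of the double cover $z_1\colon\wt C_\lambda\to T$. The direct image of its line bundle is the sum of line bundles of degrees $1$ and $-1$, so $h^0(p_1+p_2)=1$.
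\end{proof}

\section{Rigid surfaces of slope less than two}\label{sec:Low}

Fix a rational number $1<r<2$. Choose a prime $\ell\ge11$ so large that $v:=100(\ell^2-1)$ satisfies
\begin{equation}\label{eq:v}
2-\frac4{v+4}>r .
\end{equation}
Choose $P\in T^1$ of order $5$ and $Q\in T$ of order $\ell$, and set $\lambda:=\mu(P,Q)$. Then $|\lambda|_5=|x(P)|_5^{1/2}>1$, so \S\ref{sec:Pencil} applies, and $C_\lambda$ contains the torsion point $(P,Q)$.

Let $N\equiv1\pmod{5\ell}$ be a large integer. Put $\alpha=2N-1$, $\beta=\alpha+2\zeta$, and $\Delta=1-\alpha\beta$. Modulo $5\ell$, the elements $\alpha,\ \alpha+1,\ \beta,\ \beta+1,\ \Delta$ have norms $1,4,7,12,4$, so they are all prime to $5\ell$. Both $\alpha$ and $\beta$ are congruent to $1$ modulo $2$. Define an isogeny of degree $|\Delta|^2$ by
\[
\varphi\colon T\times T\to A_0,\qquad (z,w)\mapsto(z_1,z_2)=(z+\beta w,\ \alpha z+w).
\]
We have $z_3=2\gamma(z,w)$, where $\gamma(z,w):=Nz+(N+\zeta)w$.

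For $m\ge1$, let $T_m=\bbC/(\bbZ+m\zeta\bbZ)$, which covers $T$ with degree $m$. Set $A=T_m\times T$. Let $\Phi\colon A\to A_0$ be the isogeny induced by $\varphi$, of degree $t:=m|\Delta|^2$, and regard $\gamma$ also as a map $A\to T$. Define
\[
F_1=\Phi^{-1}(Z_1),\qquad F_2=\Phi^{-1}(Z_2),\qquad C=\Phi^{-1}(C_\lambda),\qquad \Gamma=F_1+F_2+C .
\]
The singular points of $\Gamma$ are ordinary quadruple points, at the $t$ points of $\ker\Phi$. Let $\wt C$ be the normalization of $C$, and let $\calN$ be the pullback of $\calN_\lambda$ to it. Thus $\calN$ is the subsheaf of $\omega_{\wt C}$ of sections vanishing over $\ker\Phi$.

\begin{lem}\label{lem:Gamma}
The curves $F_1,F_2,C$ are irreducible, and $\Gamma$ is divisible by $2$ in $\Pic(A)$. Moreover:
\begin{enumerate}
\item $H^0(\wt C,\calN\otimes\eta)=0$ for general $\eta\in\Pic^0(A)$;
\item away from $\ker\Phi$, the zeros of any nonzero section of $\calN$ are cut out by $\gamma^*\Theta$, for some effective divisor $\Theta$ on $T$ linearly equivalent to $T[2]$.
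\end{enumerate}
\end{lem}

\begin{proof}
A homomorphism $A\to T$ has connected fibers if it is surjective on period lattices. One checks that $\bbZ+\beta R=R$ and $N\bbZ+(N+\zeta)R=R$. So $F_1$ and the fibers of $\gamma$ are connected. The curve $F_2$ is a graph, and $C$ is irreducible by Lemma \ref{lem:Curve}. The curve $\Phi^{-1}(Z_3)=\gamma^{-1}(T[2])$ consists of four fibers of $\gamma$. Hence $\Gamma\sim2F_1+2F_2+\gamma^*T[2]$ is divisible by $2$.

For $\eta\in\Pic^0(A)$, the space $H^0(\calN\otimes\eta)$ is the sum of the spaces $H^0(\calN_\lambda\otimes\eta_0)$ over all $\eta_0\in\Pic^0(A_0)$ with $\Phi^*\eta_0=\eta$. Lemma \ref{lem:Jump} gives (1).

Now take $\eta$ trivial. The number of these $\eta_0$ that are trivial on $Z_i$ is the number of components of $\Phi^{-1}(Z_i)$, namely $1,1,4$ for $i=1,2,3$. So $h^0(\calN)\le4$ by Lemma \ref{lem:Jump}. On the other hand, the divisors $F_1+F_2+\gamma^*\Theta$ are linearly equivalent to $C$, are singular along $\ker\Phi$, and do not contain $C$. They give a four-dimensional space of sections of $\calN$, which must be all of them. Since $F_1$ and $F_2$ meet $C$ only in $\ker\Phi$, this proves (2).
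\end{proof}

We next add curves to $\Gamma$. Let
\[
S:=T[10\ell]\ssm T[10],\qquad S^+:=\{z\in T:\ \alpha z\in S\}.
\]
The set $S$ has $v$ elements and is preserved by $-1$, $\alpha$ and $\beta$. The set $S^+\supset S$ has $\alpha^2v$ elements, each with $\ell$-primary part of order exactly $\ell$.

Fix a rational number $0<\theta<1$, and take $m$ with $\theta m\in\bbZ$. Let $H$ be the union of the $v$ \emph{horizontal} curves $T_m\times\{w\}$ with $w\in S$. Let $V$ be a union of \emph{vertical} curves $\{z'\}\times T$, where $z'$ runs over all $m$ lifts of each point of $S$ and over $\theta m$ of the lifts of each point of $S^+\ssm S$. The number of vertical curves is the even integer
\[
u=mv\,\big(1+\theta(\alpha^2-1)\big).
\]
Our branch curve is $B=\Gamma+V+H$.

\begin{lem}\label{lem:Incidence}
The curves of $V$ and $H$ avoid $\ker\Phi$ and are transverse to $\Gamma$. So $\Sigma$ consists of $\ker\Phi$ and the ordinary triple points $V\cap H\cap\Gamma$. Furthermore:
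\begin{enumerate}
\item $V\cap F_2$ and $H\cap F_1$ consist of triple points;
\item each vertical curve contains at most $300$ triple points;
\item each vertical curve and each horizontal curve contains a point of $V\cap H$ that is not a triple point;
\item the only section of $\calN$ vanishing at all triple points on $C$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
The incidences can be checked on $T\times T$. We have $\Delta z=z_1-\beta z_2$ and $\Delta w=z_2-\alpha z_1$. If $z\in S^+$, then $\Delta z$ is a torsion point with nonzero $\ell$-primary part, so it is not in $T^1$. The same holds for $\Delta w$ if $w\in S$. Hence $\Phi(V\cup H)$ is disjoint from $T^1\times T^1$, and in particular from the origin. The images of the vertical and horizontal directions are $(\beta,1)$ and $(1,\alpha)$. Transversality to $C$ now follows from Lemma \ref{lem:Curve}(4), and it is clear for $F_1$ and $F_2$.

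The equations of $F_2$ and $F_1$ are $w=-\alpha z$ and $z=-\beta w$, which gives (1).

Suppose that $(z,w)\in S^+\times S$ lifts to a point of $\Gamma$. By Lemma \ref{lem:Curve}(3), one of $z+\beta w$, $\alpha z+w$ and $(\alpha+1)z+(\beta+1)w$ has zero $\ell$-primary part. All coefficients are prime to $\ell$. So the $\ell$-primary part of either coordinate leaves at most three choices for that of the other. Thus each $z\in S^+$ is paired with at most $300$ elements $w\in S$, and each $w\in S$ with at most $300$ elements $z\in S$. As $v>300$, we get (2) and (3).

For (4), note that $\varphi$ is bijective on $5\ell$-torsion. Let $b$ be the $5\ell$-torsion point with $\varphi(b)=(P,Q)$. Its $\ell$-primary part is $\Delta^{-1}(-\beta Q,Q)$, so $b\in S\times S$. For $e\in T[2]$ we have $\varphi(e,e)=0$. Hence the four points $b+(e,e)$ lift to triple points on $C$. Their images under $\gamma$ are the four distinct points $\gamma(b)+\zeta e$, whose sum is $4\gamma(b)=2(P+Q)\ne0$. By Abel's theorem they do not form a divisor linearly equivalent to $T[2]$. Now apply Lemma \ref{lem:Gamma}(2).
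\end{proof}

Take $G=(\bbZ/2)^2$, and label the components of $\Gamma$, $V$ and $H$ by its three nonzero elements, one for each of the three curves. Then $g_p=0$ for all $p\in\Sigma$. Each of $\Gamma,V,H$ is divisible by $2$ and has smooth strict transform. So the labelling is admissible, and it defines a surface $X$.

\begin{prop}\label{prop:LowRigid}
If $N$ is large in terms of $\ell$, then $q(X)=2$ and $H^1(X,T_X)=0$.
\end{prop}

\begin{proof}
We verify the hypotheses of Proposition \ref{prop:Criterion}. The directions of $V,H,F_1,F_2$ have cross ratio $\alpha\beta$, which is not real.

\emph{The trivial character.} Take an element of $W_0$. After subtracting a translation invariant vector field, we may assume that its components on $F_1$ and $F_2$ are zero. Then $v_p=0$ for $p\in\ker\Phi$.

The component on a vertical curve is a constant $f\,\partial_z$, and on a horizontal curve it is a constant $f'\partial_w$. At a triple point, $v_p=(f,f')$ is formed from the constants of the two curves through $p$. Matching gives $\alpha f+f'=0$ if $p\in F_2$, and $f+\beta f'=0$ if $p\in F_1$. By Lemma \ref{lem:Incidence}(1),
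\[
\max|f|\le\frac{\max|f'|}{\alpha}\le\frac{\max|f|}{\alpha|\beta|}.
\]
So all these constants vanish, and hence so does every $v_p$. The component on $\wt C$ is then a section of $\calN$ vanishing at the triple points. It is zero by Lemma \ref{lem:Incidence}(4).

\emph{Irregularity.} A nontrivial character gives weight $0$ to one of $\Gamma,V,H$ and weight $\frac12$ to the other two. Only the curve of weight $0$ carries sections $s_i$ in $W_\chi$. At triple points $k_p=1$, and these are the only points of $\Sigma$ on $V\cup H$. So Lemma \ref{lem:KV}, with $B_i$ vertical or horizontal, gives $H^1(Y,\calL_\chi^{-1})=0$.

\emph{The characters giving weight zero to $V$ or $H$.} Here $k_p=2$ on $\ker\Phi$, so $v_p=0$ there. By Lemma \ref{lem:Incidence}(3), each curve of weight zero has $\calL_\chi\cdot D_i>0$, so $s_i=0$. Each remaining $v_p$ has degree zero and has a zero. Thus $W_\chi=0$.

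\emph{The character giving weight zero to $\Gamma$.} Now $\calM_\chi\equiv\frac12(V+H)$. By Lemma \ref{lem:Incidence}(1), the degrees of $\calL_\chi$ on the strict transforms of $F_1$ and $F_2$ are
\[
\tfrac12\big(u|\beta|^2-mv\big)\qquad\text{and}\qquad\tfrac12\big(mv\alpha^2-u\big).
\]
Both are positive, the second because $\theta<1$. So the sections on these two curves vanish. Then $v_p$ has two zeros for $p\in\ker\Phi$, and hence vanishes. It follows that the section $s$ on $\wt C$ lies in $H^0(\calN\otimes\calL_\chi^{-1})$.

Let $\eta\in\Pic^0(A)$ be general. The bundle $\calM_\chi\otimes\eta$ has $uv/4>300u$ independent sections. By Lemma \ref{lem:Incidence}(2), some nonzero section vanishes at all triple points. It does not vanish identically on $C$. Indeed, the intersection number of $\calM_\chi-C$ with a vertical curve is
\[
\tfrac v2-|\beta|^2-1-|\beta+1|^2,
\]
which is negative for large $N$. We thus obtain a nonzero section of $\calL_\chi\otimes\eta$ on $\wt C$. Its product with $s$ lies in $H^0(\calN\otimes\eta)$, which is zero by Lemma \ref{lem:Gamma}(1). So $s=0$. Finally $v_p=0$ at each triple point, since it has degree zero and matches the zero section on $\Gamma$.
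\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main} for $1<r<2$]
By Lemma \ref{lem:Ample} and Proposition \ref{prop:LowRigid}, it remains to arrange the slope. Let $\tau$ be the number of triple points, and put $\nu:=\Gamma\cdot V+\Gamma\cdot H+V\cdot H$. We have $\Gamma^2=16t$, $e(\wt C)=-4t$ and $|\Sing D|=\nu-3\tau$. So \eqref{eq:Chern} gives
\[
c_1^2(X)=12t+2\nu-\tau,\qquad c_2(X)=12t+\nu+\tau .
\]
Since $\Gamma\sim\Phi^*(2Z_1+2Z_2+Z_3)$,
\[
\nu=u\big(2|\beta|^2+2+|\beta+1|^2\big)+mv\big(2+2\alpha^2+(\alpha+1)^2\big)+uv .
\]
The number of triple points on a vertical curve depends only on the point of $S^+$ below it, and $\tau\le300u$. Therefore $c_1^2(X)/m$ and $c_2(X)/m$ are affine functions of $\theta$, with integer coefficients independent of $m$. Let $\rho(\theta)$ be their quotient, regarded as a function on $[0,1]$.

Keep $\ell$ fixed and let $N\to\infty$. Then $t/m\sim16N^4$ and $\tau/m=O(N^2)$. At $\theta=0$ we have $\nu/m=O(N^2)$, while at $\theta=1$ we have $\nu/m\sim48vN^4$. Hence
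\[
\rho(0)\to1,\qquad\rho(1)\to\frac{12+6v}{12+3v}=2-\frac4{v+4}.
\]
By \eqref{eq:v}, we can fix a large $N$ with $\rho(0)<r<\rho(1)$. The equation $\rho(\theta)=r$ is linear with rational coefficients, so it has a rational solution $0<\theta<1$. Every $m$ with $\theta m\in\bbZ$ then gives a surface of slope $r$. Its Euler characteristic is proportional to $m$, so these surfaces are pairwise nonisomorphic.
\end{proof}

\section{The lower bound}\label{sec:Bound}

\begin{proof}[Proof of Proposition \ref{prop:Bound}]
Let $O$ be the kernel of the contraction map
\[
H^2(X,T_X)\to\Hom\big(H^0(X,\Omega_X^1),H^2(X,\calO_X)\big).
\]
By \cite[Cor.\ B]{Manetti}, the Kuranishi space of a compact K\"ahler manifold $X$ is the zero fiber of a holomorphic germ $H^1(X,T_X)\to O$. When $X$ is rigid this space has dimension zero \cite[Thm.\ 2.3]{BauerCatanese}. Hence $h^1(T_X)\le\dim O$.

Under Serre duality, the transpose of the contraction map is the multiplication
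\[
H^0(\Omega_X^1)\otimes H^0(K_X)\to H^0(\Omega_X^1\otimes K_X).
\]
There are $d$ holomorphic one-forms that are independent at a general point. Multiplication is injective on the tensor product of their span with $H^0(K_X)$. So $\dim O\le h^2(T_X)-d\,p_g$. Since $H^0(X,T_X)=0$, Riemann--Roch gives
\[
d\,p_g\le h^2(T_X)-h^1(T_X)=2K_X^2-10\chi(\calO_X).
\]

Now use $p_g=\chi(\calO_X)+q-1$ and $c_2=12\chi(\calO_X)-K_X^2$. If $d=1$, then $2K_X^2\ge11\chi(\calO_X)$, which says that $13c_1^2\ge11c_2$. If $d=2$, then $q\ge2$ and $K_X^2\ge6\chi(\calO_X)+q-1>6\chi(\calO_X)$, which says that $c_1^2>c_2$.
\end{proof}

\end{document}
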